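\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{font=\normalfont,label=\upshape{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\stA}{\mathscr{A}}
\newcommand{\stN}{\mathscr{N}}
\newcommand{\stT}{\mathscr{T}}
\newcommand{\stX}{\mathscr{X}}
\newcommand{\stY}{\mathscr{Y}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
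\newcommand{\sR}{\mathcal{R}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\begin{document}

\title[Resolution by algebraic stacks]{Resolution of quasi-excellent schemes in positive characteristic by algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E15, 14A20, 14B12, 13F40}
\keywords{Resolution of singularities, quasi-excellent schemes, wild stacks, algebraization, alterations}

\begin{abstract}
We prove that every reduced noetherian quasi-excellent scheme of characteristic $p$ has a log resolution by a regular algebraic stack with finite stabilizers. The resolution is proper and birational, and it is an isomorphism over the locus that is already resolved. There is no condition on the prime, the dimension or the residue fields. We deduce resolution up to quotient singularities, the existence of regular compactifications by stacks, and a characterization of quasi-excellence.
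\end{abstract}

\maketitle

\section{Introduction}

Grothendieck conjectured that every reduced quasi-excellent scheme has a resolution of singularities \cite[IV, 7.9.6]{EGA}. We prove that this is true in positive characteristic, in its strong form, if the resolution is allowed to be an algebraic stack with finite stabilizers.

\begin{theorem}[Resolution by stacks]\label{T:main}
Let $X$ be a reduced noetherian quasi-excellent scheme over $\FF_p$ and let $Z\subset X$ be a nowhere dense closed subset. Let $U\subseteq X$ be the open locus where $X$ is regular and $Z$ is empty or a simple normal crossings divisor. Then there exist an algebraic stack $\stY$ and a proper morphism $f\colon\stY\to X$ with finite diagonal such that
\begin{enumerate}
\item $\stY$ is regular;
\item $f^{-1}(U)$ is dense in $\stY$ and $f^{-1}(U)\to U$ is an isomorphism;
\item $f^{-1}\bigl(Z\cup(X\smallsetminus U)\bigr)$ is the support of a simple normal crossings divisor; and
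\item $\stY$ is the quotient of a scheme by a group of upper triangular matrices, and its coarse space is projective over $X$.
\end{enumerate}
\end{theorem}

The scheme $X$ need not be $F$-finite, separated or of finite dimension. The stabilizers of $\stY$ may be non-reduced and need not be linearly reductive. Destackification \cite{BR} therefore does not apply, and we do not obtain a resolution by a scheme. We also do not treat mixed characteristic; see Remark~\ref{R:mixed}.

Grothendieck's conjecture is known in characteristic zero \cite{Hir,Tem08} and in dimension at most three \cite{Lip,CP}. In characteristic zero, stacks give much simpler algorithms \cite{ATW,McQ}, and Abramovich and Temkin recently showed that tame weighted blow-ups do not suffice for a related problem in characteristic two \cite{AT}. For varieties over perfect fields, a proof of resolution when $p$ is large compared with the dimension is sketched in \cite{JS}, and a proof for all $p$ is announced in \cite{Tian}. We use neither.

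The closest earlier results are due to de Jong and Gabber. For a variety $X$, de Jong's Galois alterations \cite{dJ96,dJ97} give a regular Deligne--Mumford stack that is proper over $X$. It is birational to $X$ only up to a purely inseparable extension, and it may change the regular locus. For a quasi-excellent scheme, Gabber's weak local uniformization \cite[Exp.~VII]{ILO} gives a covering by regular schemes that are generically finite, but not proper, over $X$.

\subsection*{Application: Quotient singularities}
Passing to coarse spaces gives a statement about schemes.

\begin{corollary}\label{C:quotient}
Let $X$ be a reduced noetherian quasi-excellent scheme over $\FF_p$. There is a projective birational morphism $Y\to X$ that is an isomorphism over the regular locus, such that
\begin{enumerate}
\item $Y$ is the geometric quotient of a regular scheme by a proper action of $\GL_n$; and
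\item \'etale-locally, $Y$ has a finite surjective cover by a regular scheme.
\end{enumerate}
\end{corollary}

\subsection*{Application: Principalization and compactification}

\begin{corollary}\label{C:compactification}
Let $S$ be a noetherian quasi-excellent scheme over $\FF_p$.
\begin{enumerate}
\item If $S$ is regular and $I\subseteq\sO_S$ is an ideal with nowhere dense zero locus, then there is a regular stack $\stY$, proper over $S$ with finite diagonal and isomorphic to $S$ outside $V(I)$, on which $I$ defines a divisor with simple normal crossings support.
\item Every regular scheme that is separated and of finite type over $S$ is the complement of a simple normal crossings divisor in a regular stack that is proper over $S$ with finite diagonal.
\end{enumerate}
\end{corollary}

\subsection*{Application: A characterization of quasi-excellence}
Grothendieck proved that the existence of resolutions forces quasi-excellence \cite[IV, 7.9.5]{EGA}. With stacks this becomes an equivalence.

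\begin{corollary}\label{C:characterization}
A noetherian scheme $S$ over $\FF_p$ is quasi-excellent if and only if every integral scheme of finite type over $S$ is the target of a proper birational morphism, with finite diagonal, from a regular algebraic stack.
\end{corollary}

\subsection*{Method: Algebraization of a tube}
By the localization argument of \cite{Tem08}, we may work over a complete local ring and assume that the singularities lie in the closed fiber, a divisor $\{r=0\}$. One would like to algebraize along this fiber, as in \cite{Art,Elk,AHHR}. But the fiber is a projective stack with wild stabilizers, and those theorems do not apply to it. Instead, we embed a torsor over our stack in a formal affine space and consider the tube of radius $r^N$ around it. The tube depends only on the equations modulo a power of $r$, so it is algebraic.

We resolve the tube equivariantly for the translations of size $r^N$ (Theorem~\ref{T:equivariant}). These translations move the torsor in all normal directions, which forces its strict transform to be regular (Proposition~\ref{P:local}). Some of the translations act on a $p$-basis of the residue field. This is what allows arbitrary residue fields.

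The equivariant resolution uses de Jong's induction by curve fibrations, with fibers $\PP^1$ as in \cite{BP}. Alterations of the base cannot be chosen equivariantly, so we replace them by canonical birational stacks. These are related to the stacks of branchvarieties of \cite{AK}. The curves in the next step of the induction are then stacks with non-reduced stabilizers, and we prove a semistable modification theorem for them (Proposition~\ref{P:nodal}). The flat equivalence relations used there are akin to the effective models of \cite{Rom12}.

\subsection*{Conventions}
All schemes are over $\FF_p$, and quasi-excellent schemes are noetherian. \emph{Projective} means proper with a relatively ample line bundle. A divisor on a regular stack has \emph{simple normal crossings} (snc) if its irreducible components are regular and meet transversally.

\section{Models and lattices}\label{S:models}

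In this section we introduce the stacks that we use and show how to construct and extend them. Let $S$ be an integral normal quasi-excellent scheme with function field $K$. A vector bundle on a stack is \emph{faithful} if its frame bundle is an algebraic space. It is \emph{flagged} if it is given with a complete flag of subbundles.

\begin{definition}
A \emph{model} of $S$ is an integral normal algebraic stack $\stY$, proper and birational over $S$ with finite diagonal, that has a flagged faithful vector bundle and whose coarse space is projective over $S$.
\end{definition}

We use the following facts freely. A model has a finite surjective cover by an integral normal scheme \cite[Thm.~2.7]{EHKV}. By Chevalley's theorem, the frame bundle of a faithful bundle is therefore affine over the coarse space. A normalized blow-up of a model is a model: the norm of an ample line bundle on a finite cover is ample on the coarse space. Finally, two dominant $S$-morphisms from an integral normal stack to a model are uniquely isomorphic, because the diagonal is finite.

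\begin{definition}
A \emph{valued point} of $S$ is a dominant morphism $\xi\colon\Spec O\to S$, where $O$ is a valuation ring with algebraically closed fraction field $C$. Let $V$ be a finite-dimensional $K$-vector space. A \emph{lattice} $\Lambda$ in $V$ assigns to every valued point a free $O$-submodule $\Lambda_\xi\subset V_C$ of full rank, subject to the following condition: locally on $S$, there are finitely many homogeneous forms $\Phi_j\in\Sym V^\vee$ of positive degree such that
\[
\Lambda_\xi=\{v\in V_C : \Phi_j(v)\in O\text{ for all }j\}\quad\text{for all }\xi.
\]
\end{definition}

A valued point lifts uniquely to any stack that is proper and birational over $S$ with finite diagonal. A vector bundle $\sW$ on such a stack \emph{induces} $\Lambda$ if its generic fiber is $V$ and $\xi^*\sW=\Lambda_\xi$ for all $\xi$.

\begin{proposition}[Blow-up of a lattice]\label{P:lattice}
Let $\Lambda$ be a lattice on $S$. There is an integral normal stack $S_\Lambda$, proper and birational over $S$, with finite diagonal and projective coarse space, and with a faithful bundle that induces $\Lambda$. Moreover:
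\begin{enumerate}
\item The formation of $S_\Lambda$ commutes with regular base change.
\item Let $S_0\subseteq S$ be open. Let $\stY$ be an integral normal stack, proper, quasi-finite and birational over $S_0$ with finite diagonal. If a faithful bundle on $\stY$ induces $\Lambda|_{S_0}$, then $S_\Lambda|_{S_0}=\stY$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n=\dim V$. Suppose first that $S=\Spec A$ and that $\Lambda$ is defined by the forms $\Phi_j$. Let $\sA\subset K[V^n]$ be the ring of polynomials in $(e_1,\dots,e_n)\in V^n$ that take integral values on $\Lambda_\xi^n$ for all $\xi$. It is graded and stable under $\GL_n$. By the valuative criterion, it is the integral closure of $A[\Phi_j(e_i)]$. The $\Phi_j$ have no nontrivial common zero, since the $\Lambda_\xi$ are bounded. Hence $\sA\otimes_AK=K[V^n]$ and $\sA$ is finitely generated. Its formation commutes with regular base change, so the construction below glues and satisfies (1).

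The $O$-points of $\Spec\sA$ over $\xi$ are the tuples in $\Lambda_\xi^n$. The ring $\sA^{\SL_n}$ is spanned by elements $a\det^m$ with $a\in K$. Let $P\subseteq\Spec\sA$ be the locus where one of these with $m>0$ is invertible, and put $S_\Lambda=[P/\GL_n]$. This stack is birational to $S$. The ring $\sA^{\SL_n}$ is finitely generated and $S_\Lambda\to\Proj\sA^{\SL_n}$ is an adequate moduli space, hence universally closed \cite{Alp}.

On a tuple in $P(O)$ some $a\det^m$ is a unit. The tuple thus has maximal determinant in $\Lambda_\xi^n$, so it is a basis. Any two points of $P(O)$ over $\xi$ therefore differ by $\GL_n(O)$. By the valuative criterion \cite[0894]{Stacks}, the affine morphism $P\times\GL_n\to P\times_SP$ is proper. Thus $S_\Lambda$ is proper with finite diagonal. It follows that $P(O)$ is the set of all bases of $\Lambda_\xi$, so the tautological bundle induces $\Lambda$.

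In (2), the elements of $\sA$ are regular on the frame bundle of $\stY$ by normality. This gives a representable morphism $\stY\to S_\Lambda|_{S_0}$. It is proper, quasi-finite and birational, and its target is normal. Hence it is an isomorphism.
\end{proof}

A complete flag in $V$ turns $S_\Lambda$ into a model: take the normalized closure of the flag in the flag bundle. This changes nothing where the flag already extends to subbundles.

\begin{proposition}[Extension of models]\label{P:extension}
Every model of a dense open subscheme of $S$ is the restriction of a model of $S$.
\end{proposition}

\begin{proof}
Let $\stY$ be the model, $Y$ its coarse space and $\sW$ a flagged faithful bundle with generic fiber $V$. Extend $Y$ to a normal scheme $\overline Y$ that is projective and birational over $S$. Choose a finite cover $Y'\to\stY$ by an integral normal scheme with function field $L$. Blowing up the normalization of $\overline Y$ in $L$ outside $Y'$, we obtain a proper morphism $\overline Y'\to\overline Y$ such that $\sW|_{Y'}$ extends to a vector bundle $\overline\sW$ on $\overline Y'$. A proper morphism that is finite over an open subscheme becomes finite after a blow-up outside that subscheme and a strict transform \cite[Cor.~5.7.10]{RG}. We may therefore assume that $\overline Y'\to\overline Y$ is finite.

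For a valued point $\xi$ of $\overline Y$, let $\Lambda_\xi$ be the intersection of the modules $\xi'^*\overline\sW$, where $\xi'$ runs over the finitely many lifts of $\xi$. Locally on $\overline Y$, choose generators $\ell_j\in V^\vee\otimes_KL$ of $\overline\sW^\vee$. The coefficients of the characteristic polynomials of the $\ell_j(v)$ over $K$ are forms that define $\Lambda$. Thus $\Lambda$ is a lattice, and $\overline Y_\Lambda$ extends $\stY$ by Proposition~\ref{P:lattice}(2). Finally, take the closure of the flag.
\end{proof}

\section{Families of stacky curves}\label{S:curves}

In this section we prove the two results on curves that drive the induction. Let $S$ be as in Section~\ref{S:models} and projective over an affine scheme. Let $\stY$ be a model of a $\PP^1$-bundle over $S$, with generic fiber $\PP^1_K$. Let $x$ be a coordinate on $\PP^1_K$, let $Y$ be the coarse space of $\stY$, and let $\sW$ be a faithful bundle of rank $n$.

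For a valued point $\xi$ of $S$, let $\stY_\xi$ be the normalization of the closure of the generic fiber in $\stY\times_S\Spec O$. We apply the reduced fiber theorem \cite{BLR}, \cite[Thm.~3.5.5]{Tem10} to the frame bundle of $\sW$. It gives a normal alteration $S'\to S$ such that the normalized main component $\stY'$ of $\stY\times_SS'$ is flat over $S'$ with geometrically reduced fibers. Every $\stY_\xi$ is a base change of $\stY'$. In particular, it is of finite presentation and has reduced fibers.

\subsection{Flat families over a birational base}
We call a vector bundle $\sM$ on $\stY$ \emph{sufficient} if for every $\xi$ the evaluation map
\[
H^0(\stY_\xi,\sM)\otimes\sM^\vee\to\sO_{\stY_\xi}
\]
is a surjection of modules on $\stY\times_S\Spec O$.

\begin{lemma}\label{L:sufficient}
Let $\sL$ be a line bundle on $Y$ that is ample over $S$.
\begin{enumerate}
\item The bundle associated with $(\sW,\sL)$ and a suitable representation of $\GL_n\times\GG_m$ over $\FF_p$ is sufficient. A twist of a sufficient bundle by a relatively globally generated line bundle is sufficient.
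\item Let $S^\flat\to S$ be a normal projective modification over which the strict transform $Y^\flat$ of $Y$ is flat. For every vector bundle $\sM$ on $\stY$, the modules $H^0(\stY_\xi,\sM)$ form a lattice $\Lambda_\sM$ on $S^\flat$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The frame bundle of $(\sW,\sL)$ is quasi-affine over $S$. Over an affine open of $S'$, the coherent sheaf $\sO_{\stY'}$ on $\stY\times_SS'$ is therefore a quotient of the bundle associated with a representation. Take the dual of the direct sum over a finite affine cover. The second claim is clear.

(2) Choose a finite cover of $\stY_\xi$ by a normal projective $O$-curve. The sections of $\sM$ on the cover form a finite free module, and $H^0(\stY_\xi,\sM)$ is a saturated submodule. It is thus finite free.

It remains to find forms. The algebra $\Sym\sM^\vee$ is finite over its invariants, which form a finitely generated graded $\sO_Y$-algebra. Locally on $S$, after replacing $\sL$ by a power, there are thus finitely many homogeneous polynomial maps $\Psi_j\colon\sM\to\sL$ with no common zero outside the zero section. A section $s$ on $\PP^1_C$ extends over $\stY_\xi$ if and only if all the $\Psi_j(s)$ do. Locally on $S^\flat$, two sections of some $\sL^a$ define a finite morphism $Y^\flat\to\PP^1_{S^\flat}$. Then $\Psi_j(s)$ extends if and only if the characteristic polynomial of $\Psi_j(s)^a$ for this morphism has integral coefficients. These coefficients are homogeneous forms in $s$, defined over $K$.
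\end{proof}

\begin{proposition}\label{P:flat}
Let $\sM$ be sufficient. Let $\stT$ be a model of $S^\flat$ on which $\Lambda_\sM$ is induced by a vector bundle. Then the normalized main component $\stN$ of $\stY\times_S\stT$ is flat over $\stT$, and $\stN\times_\stT\Spec O=\stY_\xi$ for every valued point $\xi$.
\end{proposition}

\begin{proof}
Local sections of the bundle that induces $\Lambda_\sM$ are sections of $\sM$ on $\stN$, since $\stN$ is normal. As $\sM$ is sufficient, $\stY_\xi\to\stN\times_\stT\Spec O$ is a closed immersion. Since $Y^\flat$ is flat, $\stN$ is equidimensional over the normal stack $\stT$, and hence universally open \cite[IV, 14.4.4]{EGA}. The closed immersion is thus surjective. So the special fiber of $\stY_\xi$ is the reduction of the corresponding geometric fiber of $\stN$. It is Cohen--Macaulay, being a reduced one-dimensional stack with finite stabilizers.

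Let $T\to\stT$ be a smooth chart and let $Q$ be the frame bundle of $\sW$ on $\stN_T$. \'Etale-locally, $Q$ is finite over a smooth $T$-scheme $\Omega$ of the same relative dimension. View $\sO_Q$ as a torsion-free sheaf on $\Omega$, and let $\Omega'$ be the closure of the generic point in the Grassmannian of its quotients of full rank.

Consider a valued point of $\Omega'$, lying over $\xi$. The quotient of $\sO_Q\otimes_TO$ by its torsion is the structure sheaf of a chart of $\stY_\xi$. It is flat over $O$ with Cohen--Macaulay fibers, hence locally free on $\Omega\times_T\Spec O$. The center of our valued point in the Grassmannian is therefore a fiber of the structure sheaf of the reduced geometric fiber of $Q\to T$. It depends only on its image in $\Omega$. Thus $\Omega'\to\Omega$ is quasi-finite, and so an isomorphism by Zariski's main theorem. We conclude that $\sO_Q$ is locally free on $\Omega$, which proves both claims.
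\end{proof}

\subsection{Nodal models}
We call a valued point \emph{analytic} if $C$ is complete for a nontrivial valuation of rank one. We use the standard description of models of curves over such a field \cite{BPR}. A \emph{vertex set} is a nonempty finite set of points of type $2$ in the Berkovich curve. Vertex sets correspond to normal projective models over $O$. The closed points of the special fiber correspond to the connected components of the complement of the vertex set, which we call \emph{residue domains}. The model is semistable if and only if these are open discs and annuli.

Let $\Sigma_\xi$ be the vertex set of the coarse space of $\stY_\xi$. For a vertex set $\Sigma\supseteq\Sigma_\xi$, let $\stY_{\xi,\Sigma}$ be the normalized pull-back of $\stY_\xi$ to the corresponding model. We say that $\stY_{\xi,\Sigma}$ is \emph{nodal} at a residue domain if, at the corresponding point, its special fiber is smooth or smooth-locally isomorphic to $\{uv=0\}$. This depends only on the residue domain, and not otherwise on $\Sigma$.

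\begin{proposition}[Semistable modification]\label{P:nodal}
Let $\rho\in K^\times$. There exist nonzero polynomials $F\in K[T_1,\dots,T_m][x]$ and $\psi\in K[x]$ with the following properties for every analytic point $\xi$.
\begin{enumerate}
\item Give $C(T_1,\dots,T_m)$ the Gauss norm. The images in $\PP^{1,\an}_C$ of the roots of $F$ form a vertex set $\Sigma_F\supseteq\Sigma_\xi$.
\item Let $\Sigma\supseteq\Sigma_F$ be a vertex set contained in the convex hull of $\Sigma_F$, and let $D\subset\Aff^{1,\an}_C$ be a residue domain of $\Sigma$. Then either $\stY_{\xi,\Sigma}$ is nodal at $D$, or $D$ is an open disc that contains a root $a$ of $\psi$ but does not contain $a+\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the stable modification theorem \cite[\S1]{Tem10}: after a normal alteration of the base, a flat pointed curve with smooth generic fiber has a unique minimal semistable modification, and this modification is projective.

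\step{Step 1: A semistable cover.}
Choose a finite normal extension $L/K(x)$ that contains the function field of a finite cover of $\stY$. Let $K'$ be the algebraic closure of $K$ in $L$ and let $\Pi=\operatorname{Aut}(L/K(x))$. We enlarge $K'$ and its normal projective model $S'\to S$ as needed, and we make all the data below stable under $\Pi$. We may assume that there is a projective semistable curve $X_0\to S'$, with smooth generic fiber and function field $L$, together with a morphism $X_0\to\stY$.

Cover $X_0$ by finitely many affine opens on which $\sW$ is free. On each, choose algebra generators $f\in L$ over the base and a basis of $\sW$. Discard the generators with $df=0$. Record the basis as a matrix $g\in\GL_n(L)$ relative to a fixed basis of $\sW$ over $K(x)$.

Let $E=L\otimes_{K'(x)}L$, viewed as an $L$-algebra through the first factor, and write $a'=1\otimes a$. Let $\nu=\dim_LE$. The ring $E$ is a product of local rings with residue field $L$. Choose an $L$-basis compatible with this product. For each pair $(f,g)$, put $\gamma=g^{-1}g'\in\GL_n(E)$, and form the matrix whose columns are the coordinates of the monomials
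\[
(f'-f)^d\prod_{i,j}\gamma_{ij}^{d_{ij}},\qquad 0\le d,d_{ij}<\nu.
\]
Let $\mu$ run over the nonzero minors of these matrices and their $\Pi$-conjugates.

Call a point of the generic fiber of $X_0$ \emph{essential} if it is a zero or a pole of some $\mu$ or some $df$. Let $\psi$ be a polynomial whose roots are the finite values of $x$ at the essential points. Mark the essential points, and also all points over $a+\rho$ for every root $a$ of $\psi$. Let $X_1\to X_0$ be the stable modification with these marks.

Let $(df)$ be the invertible fractional ideal defined by $df$ as a rational section of the logarithmic dualizing sheaf of $X_1/S'$. Let $X_2\to X_1$ be the blow-up of the product of the following ideals: those of the singular loci of $X_0/S'$ and $X_1/S'$, and all fractional ideals
\begin{equation}\label{E:ideals}
(\mu_1)+(df)^d(\mu_2),\qquad 0\le d\le\nu^2 .
\end{equation}
Let $s_1,\dots,s_m$ generate an ample line bundle on $X_2$. Let $F$ be the norm from $L$ to $K(x)$ of $\sum T_js_j/s_1$, scaled so that its coefficients are coprime elements of $K[x]$.

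\step{Step 2: Vertex sets.}
Lift $\xi$ to $S'$ and let $X^\an$ be the analytic generic fiber. The zeros of $\sum T_js_j$ map precisely to the vertices of the normalized model given by $X_2$. By $\Pi$-invariance, their image in $\PP^{1,\an}_C$ does not depend on the lift. This proves (1).

The ideals that we blew up are monomial on $X_1$. The vertices of $X_2$ therefore lie on the skeleton of the marked curve $X_1$. The image of this skeleton is connected, so it contains the convex hull of $\Sigma_F$. Since $L/K'(x)$ is normal, the skeleton is the full preimage of its image. Hence the preimage $\widetilde\Sigma$ of $\Sigma$ lies on the skeleton, and it is the vertex set of a semistable model of the marked curve.

Let $\widetilde D$ be a residue domain of $\widetilde\Sigma$ over $D$. It maps onto $D$. If it contains an essential point, then it is a disc with no other marked point, and we are in the second case of (2). Assume from now on that it contains no essential point. We have subdivided every edge of $X_1$ at its midpoint. So if $\widetilde D$ is an annulus, no automorphism of the cover exchanges its ends.

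One of our generators $f$ is an open immersion on $\widetilde D$. This is clear over a smooth point of $X_0$. At a node $u_0v_0=\varpi$ of $X_0$, write
\[
f=\text{constant}+\alpha u_0+\beta v_0+\cdots.
\]
The reductions of the pairs $(\alpha,\beta)$ span a plane. On the annulus $|u_0|>|v_0|$ take $f$ with $\alpha$ a unit, and argue symmetrically on $|u_0|<|v_0|$. On the residue disc $u_0/\sqrt\varpi\equiv w_0$, take $f$ with $\alpha-\beta w_0^{-2}$ a unit. Since the midpoint is a vertex, $\widetilde D$ lies in one of these regions.

\step{Step 3: A free algebra.}
Let $A\subset B$ be the henselian local rings, at $D$ and $\widetilde D$, of the models with vertex sets $\Sigma$ and $\widetilde\Sigma$. They are normal domains. If $\widetilde D$ is a disc, then $B=O[t]^h$ with $t=(f-c_0)/c_1$ for some $c_0,c_1\in C$, and we put $\tau=t'-t$. If it is an annulus, then $B=(O[u,v]/(uv-\varpi))^h$ with $u=(f-c_0)/c_1$, and we put $\tau=u'/u-1$. In both cases $\tau=\lambda(f'-f)$. On a disc $\lambda$ is a constant, and on an annulus $\lambda^{-1}=f-c_0$ generates $(df)$.

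Choose a basis $g$ that is valid at our point. The algebra $\Frac B\otimes_{\Frac A}\Frac B$ is a product of some of the factors of $E\otimes_L\Frac B$. In it, consider the subalgebra
\[
\sR=B[\tau,\gamma_{ij}].
\]
The elements $\tau$ and $\gamma_{ij}$ are integral over $B$. So are $(\det\gamma)^{-1}$ and, for an annulus, $u/u'$. Indeed, this can be checked modulo nilpotents, where $a'$ becomes a conjugate of $a$. Thus $\sR$ is finite over $B$. Since $B$ is henselian, $\sR$ contains the second copy of $B$. It is stable under the exchange of the two factors.

We claim that $\sR$ is free over $B$. As $B$ is normal, $\sR$ is spanned by the monomials in $\tau$ and $\gamma_{ij}$ with exponents less than $\nu$. The nonzero maximal minors of this spanning set have the form $\lambda^d\mu$ with $d\le\nu^2$. On a disc, each of them is a constant times a unit. On an annulus, any two are comparable for divisibility, because the ideals \eqref{E:ideals} are invertible. So one minor divides all the others, and its columns are a basis by Cramer's rule.

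\step{Step 4: Descent.}
Let $P$ be the frame bundle of $\sW$ on $\stY_{\xi,\Sigma}$ over $A$, and let $\widetilde P=\GL_{n,B}$ be the frame bundle over $B$. Then $P$ is affine and normal, and $\widetilde P\to P$ is finite and surjective. Two generic frames $g\delta$ and $g'\delta'$ agree exactly when $\delta'=\gamma^{-1}\delta$. The closure in $\widetilde P\times_O\widetilde P$ of the generic equivalence relation of $\widetilde P\to P$ is therefore $\GL_{n,\sR}$. By Step~3 it is finite and locally free over $\widetilde P$, so it is an equivalence relation. Its ring of invariants is $\sO(P)$ by normality. Hence $\widetilde P\to P$ is finite and flat \cite[03BM]{Stacks} in the case of a disc. The special fiber of $P$ is then smooth, because that of $\widetilde P$ is.

In the case of an annulus, $\sR$ also contains $u'/u$, and the preceding description of the closure applies instead to $\widetilde P^+=\widetilde P\times\Spec\FF_p[w^{\pm1}]$, where we require that $\tilde u=uw$ be invariant. We obtain a finite flat surjection $\widetilde P^+\to P^+$ and an action of $\GG_m$ on $P^+$, scaling $\tilde u$, with $\sO(P)=\sO(P^+)^{\GG_m}$. The special fiber of $\widetilde P^+$ is the union of the regular divisors $\tilde u=0$ and $\varpi/\tilde u=0$, glued along their regular intersection. By flat descent the same holds for $P^+$.

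Taking $\GG_m$-invariants is exact and preserves normality. So the special fiber of $P$ consists of two normal schemes glued along a reduced closed subscheme. This subscheme is the fiber over the node, which is a single $\GL_n$-orbit and hence smooth. All orbits in the two branches have codimension at most one, so the branches are regular. Thus $\stY_{\xi,\Sigma}$ is nodal at $D$.
\end{proof}

\section{Equivariant resolution over affine space}\label{S:equivariant}

In this section we resolve blow-ups of affine space compatibly with small translations.

Let $k$ be a field of characteristic $p$. Fix a $p$-basis of $k$ and finitely many of its elements $b_1,\dots,b_m$. There is a unique Taylor homomorphism $k\to k[[\varepsilon_1,\dots,\varepsilon_m]]$ that lifts the identity, sends $b_j$ to $b_j+\varepsilon_j$, and fixes the rest of the $p$-basis.

Let $H$ be a split connected solvable group over $\FF_p$ with a nontrivial character $\chi$. Let $H$ act linearly on $\Aff^n$, preserving the span of the coordinates $v_1,\dots,v_i$ for every $i$. Fix positive integers $N_0,\dots,N_n$ such that $H$ preserves the span of the $v_j$ with any given value of $N_j$. Let $r$ be a further coordinate. We let $(h,c,c')\in G=H\times\Aff^n\times\Aff^m$ act by
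\[
v\mapsto h\cdot(v_j+r^{N_j}c_j)_j,\qquad b_j\mapsto b_j+r^{N_0}c'_j,\qquad r\mapsto\chi(h)r .
\]
For every $q$, this is an action of a semidirect product $G$ on the $\FF_p$-scheme $\Spec k[v,r]/(r^q)$. The subgroup $G_0=H\ltimes\Aff^n$ acts on $\Spec k[v,r]$ itself, and it is transitive on the $k$-variety $\{r\ne0\}$.

Let $\Pi_i$ be the closure of $\Aff^i$ in $\PP^1\times\PP^2\times\dots\times\PP^i$ over $\FF_p$. Then $\Pi_i\to\Pi_{i-1}$ is a $\PP^1$-bundle, and triangular affine transformations act on it. Put
\[
S_i=\Pi_i\times\Spec k[r],\qquad S_i^\circ=\Aff^i\times\Spec k[r],\qquad
\widetilde S_i=\Pi_i\times\Spec\bigl(k[G][[r]]\bigr).
\]
The projection and the action define morphisms $s,t\colon\widetilde S_i\to S_i$. The morphism $s$ is regular, and $t$ differs from $s$ by an automorphism of $\widetilde S_i$.

\begin{definition}
A model $\stY$ of $S_i$ is \emph{invariant} if it is trivial over $\{r\neq0\}$, if $s^*\stY=t^*\stY$ as models of $\widetilde S_i$, and if it has an invariant flagged faithful bundle. Here a flagged bundle $\sW$ is \emph{invariant} if its restriction to $\{r\ne0\}$ comes from a $G_0$-equivariant flagged bundle on $\Pi_i\times\Spec\FF_p[r^{\pm1}]$, and the resulting isomorphism $s^*\sW\cong t^*\sW$ extends over $\{r=0\}$.
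\end{definition}

We call an ideal \emph{invariant} if it contains a power of $r$ and its pull-backs by $s$ and $t$ agree. An ideal on $S_i$ that contains $r^q$ is invariant if and only if it is $G$-stable modulo $r^q$. Normalized blow-ups of invariant ideals preserve invariant models.

Since $G$ is connected, every divisor supported on $\{r=0\}$ in an invariant model is invariant. Since $S_i$ is regular, the coarse space of such a model has a divisor of this kind that is ample over $S_i$.

\begin{theorem}[Equivariant resolution]\label{T:equivariant}
Every invariant model of $S_i$ is dominated by an invariant model whose restriction to $S_i^\circ$ is regular and in which $\{r=0\}$ has snc support over $S_i^\circ$.
\end{theorem}

\begin{proof}
We use induction on $i$. A model of $S_0$ is normal of dimension one, so there is nothing to prove for $i=0$. Let $i>0$ and let $\stY$ be an invariant model of $S_i$. We view it as a family of curves over $S_{i-1}$, with coordinate $x=v_i$.

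\step{Step 1: An invariant blow-up.}
Apply Proposition~\ref{P:nodal} with $\rho=r^{N_i}$, and scale $F$ so that its coefficients lie in $k[v_1,\dots,v_i,r]$. The $G_0$-translates of these coefficients generate an ideal that contains some $r^q$, because $G_0$ is transitive on $\{r\ne0\}$. Let $J\subset k[v_1,\dots,v_i,r]$ be the smallest invariant ideal containing this ideal. Extend $J$ to $S_i$ by taking the schematic closure, and let $\stY^+$ be the normalized blow-up of $\stY$ along $J$.

\step{Step 2: The fibers of $\stY^+$ are nodal over $S_i^\circ$.}
Let $\xi$ be an analytic point of $S_{i-1}^\circ$ with $|r|<1$. Let $C'$ be the completed algebraic closure of $C(G)$ for the Gauss norm. The generic element of $G$ lifts $\xi$ along $s$ to a point of $\widetilde S_{i-1}$ with values in $O_{C'}$. Its image $\xi'$ under $t$ is an analytic point of $S_{i-1}$. Invariance identifies $\stY_{\xi'}$ with the base change of $\stY_\xi$. Under this identification, the coordinate on $\stY_{\xi'}$ is
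\begin{equation}\label{E:coordinate}
x'=\alpha(x+r^{N_i}c_i)+\beta,\qquad|\alpha|=1,\quad|\beta|\le1 .
\end{equation}
Let $C''\subset C'$ be the completed algebraic closure of the field generated over $C$ by the coordinates of $G$ other than $c_i$. Then $\xi'$, $\alpha$ and $\beta$ are defined over $C''$, and $c_i$ is residually transcendental over $C''$.

Only the closed unit discs $\Delta_C$ and $\Delta_{C'}$ matter in what follows. Let $\Sigma_F$ be the vertex set attached to $\xi'$, and let $\Sigma^+$ be the set of vertices of $\stY^+_\xi$ in $\Delta_C$. By the definition of $J$, the function $\log|J|$ on $\Delta_C$ is the logarithm of the Gauss norm of $t^*F$. Away from the Gauss point, it therefore fails to be harmonic exactly at the images of the roots of $F$ at $\xi'$. These are the vertices added by blowing up $J$. Since $\Sigma_F$ contains the vertices of $\stY_\xi$, we conclude that $\Sigma^+$ is the image of $\Sigma_F\cap\Delta_{C'}$ under $\Delta_{C'}\to\Delta_C$.

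A point of $\Sigma^+$ is a closed disc, and so it also defines a point of $\Delta_{C'}$. That point lies on the path from a point of $\Sigma_F$ to the Gauss point, which belongs to $\Sigma_F$. Hence $\Sigma=\Sigma_F\cup\Sigma^+$ lies in the convex hull of $\Sigma_F$. If $D\subset\Delta_C$ is a residue domain of $\Sigma^+$, then $D_{C'}$ contains no point of $\Sigma_F$. It is thus a residue domain of $\Sigma$.

We now apply Proposition~\ref{P:nodal}(2) to $D_{C'}$. A root $a$ of $\psi$ at $\xi'$ lies in $C''$. By \eqref{E:coordinate}, it has distance at least $|r^{N_i}|=|\rho|$ from every $C$-rational point. If $D_{C'}$ is an open disc containing $a$, it therefore also contains $a+\rho$. The second case is thus impossible, and $\stY^+_\xi$ is nodal at $D$. From now on we write $\stY$ for $\stY^+$.

\step{Step 3: Resolution of the base.}
Choose a line bundle $\sL$ on the coarse space $Y$, ample over $S_{i-1}$, by twisting a divisor supported on $\{r=0\}$ with an equivariant line bundle on $\Pi_i$. Lemma~\ref{L:sufficient}(1) gives a sufficient bundle $\sM$. It is flagged and invariant, since every representation has a flag that is stable under a Borel subgroup.

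After twisting, we may assume that over $\{r\ne0\}$ the graded pieces of $\sM$ have nonnegative degree on the fibers of $\Pi_i\to\Pi_{i-1}$. The direct image of $\sM$ over $\{r\ne0\}$ is then an equivariant vector bundle. The flag of $\sM$ and the order of vanishing at infinity give it an equivariant flag.

Let $S^\flat$ be the normalized closure of the generic point in the Hilbert scheme of $Y/S_{i-1}$. It commutes with regular base change. So does the lattice $\Lambda_\sM$, which depends only on the curves $\stY_\xi$ and on $\sM$. By Proposition~\ref{P:lattice}, blowing up $\Lambda_\sM$ and taking the closure of the flag gives an invariant model of $S_{i-1}$. By induction, it is dominated by an invariant model $\stT$ that is regular, with snc boundary, over $S_{i-1}^\circ$.

\step{Step 4: Resolution of the total space.}
The normalized main component $\stN$ of $\stY\times_{S_{i-1}}\stT$ is an invariant model of $S_i$. By Proposition~\ref{P:flat} and Step~2, its restriction $\stN^\circ$ to $S_i^\circ$ is flat over $\stT$ with nodal fibers. At a singular point of a fiber, a chart of $\stN^\circ$ is formally given by an equation $uv=a$ over a smooth $\stT$-scheme. The family is smooth over $\{r\ne0\}$, so $a$ is a unit times a monomial in the equations of the boundary of $\stT$. Thus $(\stN^\circ,\{r=0\})$ is log regular.

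A log regular scheme is made regular, with snc boundary, by a sequence of blow-ups in the boundary that depends only on the characteristic monoids \cite[Exp.~VIII, \S3.4]{ILO}; see also \cite{Niz}. This sequence commutes with regular morphisms. It therefore applies to $\stN^\circ$, and its centers are invariant. We extend them to $\stN$ by schematic closure and normalize.
\end{proof}

\begin{remark}\label{R:action}
Invariance of a model $\stY$ has two consequences that we use below.

First, $H$ acts on $\stY$ and on its flagged bundle. Indeed, the required isomorphisms exist over $\{r\neq0\}$ and after $r$-adic completion, and they are unique.

Second, let $\theta$ be one of the derivations $r^{N_j}\partial/\partial v_j$ or $r^{N_0}\partial/\partial b_j$. Restricting the equality $s^*\stY=t^*\stY$ to a tangent vector of $G$ gives an infinitesimal automorphism of the completion of $\stY$. It lifts to any smooth affine chart. So $\theta$ lifts to a derivation of the $r$-adic completion of the chart. The lift preserves the reduced divisor $\{r=0\}$, because $s$ and $t$ are regular. If this divisor is snc, the lift preserves the ideal of each component.
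\end{remark}

\section{Resolution along a closed fiber}\label{S:local}

In this section we prove the local step of Theorem~\ref{T:main}. We begin with a form of the Jacobian criterion.

\begin{lemma}\label{L:jacobian}
Let $A=k[[x_1,\dots,x_d]][z_1,\dots,z_n]$, and let $Q$ be a prime of $A$ that does not contain all the $x_j$. Suppose that $f_1,\dots,f_e\in A$ have linearly independent differentials in $\Omega_{A/\FF_p}\otimes\kappa(Q)$. Then the matrix $(\partial f_l)$ has rank $e$ at $Q$, where $\partial$ runs over the $\partial/\partial x_j$, the $\partial/\partial z_j$, and the $\partial/\partial b$ for $b$ in a $p$-basis of $k$.
\end{lemma}

\begin{proof}
Let $\fp=Q\cap k[[x]]$. The space $\Omega_{A}\otimes\kappa(Q)$ is the direct sum of $\Omega_{k[[x]]}\otimes\kappa(Q)$ and the span of the $dz_j$. It is thus enough to prove the lemma for $k[[x]]$ and $\fp$. Multiplying by $x_j^p\notin\fp$, we may assume that the $f_l$ are not units. The ring $k[[x,u]]/(u_1^p-f_1,\dots,u_e^p-f_e)$ is regular at the prime over $\fp$, since the equations have independent differentials. Nagata's Jacobian criterion for quotients of power series rings \cite[Thm.~30.10]{Mat} says that their Jacobian matrix, with respect to the variables and a $p$-basis, then has rank $e$. The derivatives with respect to the $u_l$ vanish, so the claim follows.
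\end{proof}

Let $(R,\fm)$ be a complete normal local domain of characteristic $p$ that is not a field. Let $\stX$ be a model of $\Spec R$ on which $\fm$ is invertible, and let $E_1,\dots,E_l$ be effective Cartier divisors on $\stX$. Choose a flagged faithful bundle $\sW$ and an ample line bundle $\sL$ on the coarse space. Let $X'\to\stX$ be the torsor of flagged frames of $\sW$ and of generators of $\sL$, $\fm\sO_\stX$ and the $\sO(E_i)$. Its group $H$ is the product of a triangular group and a split torus, and $X'$ is quasi-affine over $R$.

\begin{proposition}\label{P:local}
Suppose that, outside the closed fiber, $\stX$ is regular and the $E_i$ are regular and transversal. Then there is a model $\stY\to\stX$, isomorphic to $\stX$ outside the closed fiber, such that
\begin{enumerate}
\item $\stY$ is regular and the preimage of $V(\fm)\cup\bigcup E_i$ has snc support;
\item $\stY$ has a flagged faithful bundle that, outside the closed fiber, is associated with $X'$ and a flagged representation of $H$ over $\FF_p$; and
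\item some divisor supported in the closed fiber is relatively ample for the induced morphism of coarse spaces.
\end{enumerate}
\end{proposition}

\begin{proof}\quad
\step{Step 1: An embedding.}
Choose a coefficient field $k\subset R$ and generators $x_1,\dots,x_d$ of $\fm$. On $X'$ we have semi-invariant functions $r$ and $y_i$ that generate $\fm$ and the ideal of $E_i$. Put $z_j=x_j/r$ for $j\le d$. Add further functions $z_j$, spanning a representation of $H$, to obtain an equivariant immersion of $X'$ into
\[
\widehat A=\Spec k[[x]][z,y,r]/(x_j-rz_j : j\le d).
\]
The morphism $\widehat A\to A=\Spec k[z,y,r]$ is regular, and it is an isomorphism modulo every power of $r$. Let $I$ be the ideal of the closure of $X'$ and let $e$ be its height. Choose generators $f_1,f_2,\dots$ of $I$ that span a finite-dimensional $H$-stable space.

\step{Step 2: The Jacobian ideal.}
Let $Q$ be a point of $X'$ with $r\neq0$, and number the generators so that $f_1,\dots,f_e$ generate $I$ at $Q$. We claim that $df_1,\dots,df_e$, the $dy_i$ and $dr$ are independent in $\Omega_{\widehat A/\FF_p}\otimes\kappa(Q)$.

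The factors $\GG_m$ of $H$ that scale $r$ and the $y_i$ give derivations that preserve $I$. Applying them to a linear relation shows that it involves neither $dr$ nor any $dy_i$ with $y_i(Q)\ne0$. The remaining functions are part of a regular system of parameters at $Q$. Their differentials are independent since $\FF_p$ is perfect. This proves the claim.

By Lemma~\ref{L:jacobian}, the matrix $(\partial f_l/\partial z_j,\ \partial f_l/\partial b)$ has rank $e$ at $Q$. By quasi-compactness, finitely many elements $b_1,\dots,b_m$ of the $p$-basis suffice for all $Q$. Let $\mathfrak d$ be the ideal of $e\times e$ minors of the resulting matrix for all the generators $f_l$. Then $r^N\in\mathfrak d\sO_{X'}$ for some $N>0$.

\step{Step 3: The tube.}
We are in the setting of Section~\ref{S:equivariant}, with $v=(z,y)$ and $A=S_n^\circ$. We use the exponent $N$ for the $z_j$ and the $b_j$, and the exponent $2N$ for the $y_i$. Let $\theta_j$ run over the derivations $r^N\partial/\partial z_j$ and $r^N\partial/\partial b_j$, and put $\theta'_i=r^{2N}\partial/\partial y_i$.

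Let $J$ be the smallest invariant ideal that contains $r^{N(e+1)}$ and the $e\times e$ minors of the matrix with rows
\[
(f_l,\ \theta_1f_l,\ \theta_2f_l,\ \dots).
\]
Since $J$ contains a power of $r$, it is an ideal on $A$. Modulo $r^{2N}$, a translation fixes each $\theta_jf_l$ and adds to the first column a linear combination of the others. The group $H$ acts by row and column operations. As $f_l$ vanishes on $X'$, we get
\begin{equation}\label{E:J}
J\sO_{X'}=r^{Ne}\mathfrak d\sO_{X'}.
\end{equation}
The ideals $(y_i,r^{2N})$ are invariant as well.

Theorem~\ref{T:equivariant} gives an invariant model whose restriction $\stA$ to $A$ is regular with snc boundary, and on which $J$ and all $(y_i,r^{2N})$ are invertible. The stack $\widehat\stA=\stA\times_A\widehat A$ is also regular with snc boundary. Let $\widetilde X$ be the closure of $X'[1/r]$ in $\widehat\stA\times_{\widehat A}X'$.

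\step{Step 4: Transversality.}
We work in the complete local ring $(B,\mathfrak n)$ of a smooth chart of $\widehat\stA$, at a point of $\widetilde X$ where $r=0$. Let $t_1,\dots,t_s$ be equations for the boundary components. By Remark~\ref{R:action}, the $\theta_j$ and $\theta_i'$ lift to derivations of $B$ that preserve each ideal $(t_j)$.

The ideal $JB$ is invertible. By \eqref{E:J}, it is generated by $\det\Theta$, where $\Theta=(\theta_jf_l)_{1\le l,j\le e}$ after renumbering. Put
\[
w=\Theta^{-1}(f_1,\dots,f_e)^{\mathsf t}.
\]
By Cramer's rule and the definition of $J$, the entries $w_l$ of $w$ lie in $B$. They vanish on $\widetilde X$, because $\det\Theta$ divides a power of $r$. Applying $\theta_j$ to the equation $(f_1,\dots,f_e)^{\mathsf t}=\Theta w$ gives
\[
\theta_jw_l=\delta_{jl}\quad\text{on }\widetilde X,\qquad 1\le j,l\le e.
\]
For each $i$, either $y_i$ divides $r^{2N}$ in $B$, or $y_i'=y_i/r^{2N}$ lies in $\mathfrak n$. For the indices of the second kind, $\theta_jy'_i=0$ and $\theta'_{i'}y_i'=\delta_{i'i}$.

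Now suppose that a linear combination of the $w_l$, the $y_i'$ and the $t_j$ lies in $\mathfrak n^2$. Applying $\theta_1,\dots,\theta_e$ shows that the coefficients of the $w_l$ lie in $\mathfrak n$. Applying the $\theta'_i$ then shows the same for the $y_i'$, and so it holds for the $t_j$ too. These functions are therefore part of a regular system of parameters of $B$.

The regular germ $V(w)$ contains $\widetilde X$, and both have codimension $e$. Hence they are equal. So $\widetilde X$ is regular and $r\prod y_i=0$ has snc support on it.

\step{Step 5: The quotient.}
The group $H$ acts on $\widetilde X$ by Remark~\ref{R:action}. Let $\stY=[\widetilde X/H]$, which is algebraic by \cite{Rom05}. It is proper over $\stX=[X'/H]$ with finite diagonal, and it is isomorphic to $\stX$ outside the closed fiber. Step~4 gives (1), since $H$ is connected.

The flagged faithful bundle of $\stA$ descends to $\stY$, and its direct sum with $\sW$ is faithful. The translations act simply transitively on the fibers of $r$ over $\{r\ne0\}$. So over this locus the bundle comes from a flagged representation of $H$, which gives (2). For (3), use a relatively ample divisor supported on $\{r=0\}$ in the coarse space of $\stA$.
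\end{proof}

\begin{remark}\label{R:mixed}
Step~2 is where equal characteristic is essential. Over a Cohen ring, a regular subscheme can have $p$ as a conormal direction, and there is no translation in that direction.
\end{remark}

\section{Proofs of the main results}

In this section we prove Theorem~\ref{T:main} by noetherian induction, following \cite{Tem08}, and deduce the corollaries.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Put $Z'=Z\cup(X\smallsetminus U)$. Passing to a component of the normalization, and to the preimages of $U$ and $Z'$, we may assume that $X$ is integral and normal. For a model $\stY$ of $X$, consider the locus where $\stY$ is not regular or the preimage of $Z'$ is not an snc divisor. Its image $B(\stY)\subseteq X$ is closed, by quasi-excellence and properness.

Among the models that are trivial over $U$, such as $X$ itself, choose $\stY$ with $B=B(\stY)$ minimal. Then $B\subseteq X\smallsetminus U\subseteq Z'$. Suppose that $B$ is not empty, and let $\eta$ be one of its generic points.

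\step{Step 1: Resolution over the completion.}
Let $R_0=\sO_{X,\eta}$ and let $R$ be its completion. The map $R_0\to R$ is regular, so $R$ is a normal domain. Blow up the closed fiber of $\stY_{R_0}$ and the components of the preimage of $Z'$ that are not contained in it, and normalize. Call the result $\stX$, and let $E_i$ be the total transforms of these components. Proposition~\ref{P:local} applies to $\stX_R$ and gives a model $\stY'_R\to\stX_R$.

\step{Step 2: Descent to $R_0$.}
We use formal gluing \cite{MB}, \cite[05ES]{Stacks}: a quasi-coherent sheaf on $\stX$ is the same as a pair of such sheaves, on $\stX_R$ and on the complement of the closed fiber, with an identification on the overlap. Hence the same is true of quasi-affine morphisms.

Consider the frame bundle on $\stY'_R$ of the faithful bundle and the relatively ample divisor from Proposition~\ref{P:local}. It is quasi-affine over $\stX_R$, and outside the closed fiber it is defined over $R_0$. It therefore descends to $R_0$, along with its group action and the flag. We obtain a model $\stY'_{R_0}\to\stX$ with the same properties.

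\step{Step 3: Extension to $X$.}
Spread out $\stY'_{R_0}$ to a model $\stY'_V\to\stY_V$ over an open neighborhood $V$ of $\eta$. After shrinking $V$, this morphism is an isomorphism over $V\smallsetminus B$, and $B(\stY'_V)$ is empty. Glue $\stY'_V$ to $\stY_{X\smallsetminus B}$.

The $H$-torsor of Section~\ref{S:local} is built from bundles that are defined on all of $\stY_{X\smallsetminus B}$. By parts (2) and (3) of Proposition~\ref{P:local}, the flagged faithful bundle and an ample line bundle therefore glue too. We obtain a model of $V\cup(X\smallsetminus B)$. By Proposition~\ref{P:extension}, it extends to a model $\stY'$ of $X$. This model is trivial over $U$, and $B(\stY')\subseteq B\smallsetminus V$, which contradicts minimality.

Thus $B$ is empty, which proves (1)--(3). The torsor of flagged frames of a faithful bundle gives (4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:quotient}]
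Apply Theorem~\ref{T:main} with $Z=\emptyset$ and let $Y$ be the coarse space. The frame bundle $P$ of a faithful bundle gives (1).

For (2), let $y\in Y$. Choose a closed point of the fiber $P_y$ at which $(P_y)_{\mathrm{red}}$ is regular. Lift a regular system of parameters of $(P_y)_{\mathrm{red}}$ at this point to $P$. The lifts cut out a regular germ that is quasi-finite over $Y$ and has dimension $\dim\sO_{Y,y}$. As $Y$ is normal, an \'etale neighborhood of this germ is finite and surjective over an \'etale neighborhood of $y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:compactification}]
For (1), apply Theorem~\ref{T:main} to the blow-up of $I$ and its exceptional divisor. For (2), apply it to a reduced Nagata compactification and its boundary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:characterization}]
One implication is Theorem~\ref{T:main}. For the other we follow \cite[IV, 7.9.5]{EGA}. Every integral $S$-scheme of finite type has a dense regular open subscheme, so regular loci are open. It remains to show that $\widehat R\otimes_R\Frac R$ is regular for every local domain $R$ essentially of finite type over $S$.

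Let $\stY\to\Spec R$ be proper and birational with $\stY$ regular. Then $\stY_{\widehat R}$ is regular along the closed fiber. Its singular locus is closed, since $\widehat R$ is excellent, and so it is empty by properness. The base change of $\stY_{\widehat R}$ to $\Frac R$ is $\Spec(\widehat R\otimes_R\Frac R)$.
\end{proof}

\end{document}
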